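\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ve}{\varepsilon}
\newcommand{\Ld}{\Lambda}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\p}{\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sec}{\operatorname{Sec}}
\newcommand{\Rm}{\operatorname{Rm}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Failure of the Krylov--Safonov Harnack inequality]
{Failure of the Krylov--Safonov Harnack inequality on almost Euclidean manifolds with positive Ricci curvature}
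\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every dimension $n\geq3$ the Harnack inequality, the H\"older estimate and the ABP estimate for uniformly elliptic operators in nondivergence form fail under a lower Ricci bound, even without collapsing. Only the maximum principle survives. On any Riemannian manifold, a continuous function which obeys the maximum and minimum principles is a locally uniform limit of solutions, with ellipticity depending only on $n$, for metrics which converge uniformly to the given one and keep its strict lower Ricci bounds. We also construct an almost Euclidean metric on $\R^n$ with $2$-positive curvature operator which carries a bounded nonconstant entire solution.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the curvature hypothesis in the Krylov--Safonov theory on a Riemannian manifold $(M,g)$. For $\Ld\geq1$, we call an operator
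\[
Lu=\tr\left(A\circ D^2_gu\right)
\]
\emph{$\Ld$-elliptic} if $A$ is a smooth field of $g$-symmetric endomorphisms of $TM$ with eigenvalues in $[1,\Ld]$. In $\R^n$, nonnegative solutions of $Lu=0$ satisfy a Harnack inequality whose constant depends only on $n$ and $\Ld$ \cite{KS}.

For the Laplacian \cite{Y}, and for all uniformly elliptic operators in divergence form \cite{G,SC}, the scale-invariant Harnack inequality holds on complete manifolds with $\Ric\geq0$. Cabr\'e \cite{Ca} proved it for operators in nondivergence form under the stronger assumption $\Sec\geq0$. Seick Kim \cite{K} showed that it suffices to assume $\cM^-_{1,\Ld}(R(e))\geq0$ for all unit vectors $e$, where $R(e)X=R(X,e)e$ and $\cM^\pm_{1,\Ld}$ are Pucci's operators. This condition reduces to $\Ric\geq0$ when $\Ld=1$. Local and parabolic versions were obtained in \cite{WZ,KKL,KL}, and the recent estimates of \cite{JL} for fully nonlinear equations again assume a sectional bound. Soojung Kim \cite{Ki} extended the method to degenerate and singular equations. In that work a lower Ricci bound is enough for the $p$-Laplacian itself, while general operators of $p$-Laplacian type require a lower bound for $\cM^-_{1,\Ld}(R(e))$.

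These results leave open whether a lower Ricci bound suffices for all uniformly elliptic operators, as it does in divergence form. The problem was stated by Ni in 2002, at the end of \cite[\S1]{Ni}. In dimension two it is settled by Cabr\'e's theorem. We show that the answer is negative in every dimension $n\geq3$. The counterexamples need neither collapsing nor topology, and they occur arbitrarily close to every smooth metric. They can even have $2$-positive curvature operator, so that at most one eigenvalue of the curvature operator is negative.

The proof compares two rates. We try to turn a given function into a subsolution by adding radial bumps. This succeeds outside finitely many tiny balls, and we repeat the step inside each of them. With many balls per step, the slopes of the corrections decrease by as small a factor as we like. At the same time we concentrate positive curvature on these balls. They are placed so that each horizontal hyperplane meets at most one of them, and then the amplitude of the metric perturbation decreases only by an absolute factor per step, however many balls there are. After finitely many steps, an arbitrarily weak initial perturbation has Christoffel symbols large enough to remove what is left of the defect.

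We mention some related work. Sums of radial bumps were used in \cite{ASS} to limit the integrability of the Hessian of Euclidean supersolutions, and an iterated construction appears in \cite{Mo}. Our branching step is in that spirit. Dense conical singularities were used in \cite{DN,MV} to disprove Calder\'on--Zygmund inequalities under lower curvature bounds. Those examples have nonnegative sectional curvature, so they satisfy the Harnack inequality. Imbert and Silvestre \cite{IS} showed that in $\R^n$ the equation is needed only where the gradient is large. Theorem \ref{thm-sub} below exhibits the opposite behavior: when the metric may vary under a lower Ricci bound, a differential inequality constrains a limit function only at its critical points.

We now state the results. Manifolds are smooth, connected and without boundary, but need not be complete. We regard the curvature tensor as a symmetric form on $\wedge^2TM$, with $\Rm_g(X\wedge Y,X\wedge Y)=\langle R(X,Y)Y,X\rangle$. For a symmetric form $Q$, let $\fs_g(Q)$ be the sum of its two smallest eigenvalues with respect to $g$. The curvature operator is \emph{$2$-positive} if $\fs_g(\Rm_g)>0$. This implies $\Sec(e,e')+\Sec(e,e'')>0$ for all orthonormal $e,e',e''$, and hence $\Ric>0$.

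Throughout the paper we fix
\[
n\geq3,\qquad 1\leq q<n/2,
\]
and $\Ld=\Ld(n,q)$ denotes a large constant determined in the proof. Taking $q=1$ makes it a dimensional constant.

\begin{definition}\label{def-pert}
Let $\ve$ be a positive continuous function on $(M^n,g)$. A smooth metric $\tilde g=g+h$ is an \emph{$\ve$-perturbation} of $g$ if
\[
|h|\leq\ve,\qquad \fs_{\tilde g}(\Rm_{\tilde g}-\Rm_g)\geq-\ve,\qquad
\int_M\ve^{-q}\left(|\nabla h|+|\nabla^2h|\right)^q\leq1 .
\]
Norms, derivatives and volume are those of $g$.
\end{definition}

If $\Ric_g>cg$ or $\fs_g(\Rm_g)>c$, then the same strict bound holds for every $\ve$-perturbation once $\ve$ is small enough; see Section \ref{sec-pre}.

\begin{thm}[Flexibility of solutions]\label{thm-flex}
Let $f$ be a smooth function without critical points on $(M^n,g)$, and let $\ve$ be a positive continuous function. Then there are an $\ve$-perturbation $\tilde g$ of $g$, a $\Ld$-elliptic operator $L$ on $(M,\tilde g)$ and $u\in C^\infty(M)$ such that
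\[
Lu=0\quad\text{and}\quad |u-f|<\ve\quad\text{in }M.
\]
\end{thm}

On compact subsets, the limits of solutions can be described completely.

\begin{thm}[Only the maximum principle survives]\label{thm-char}
Let $(M^n,g)$ be noncompact and $f\in C(M)$. The following are equivalent.
\begin{enumerate}[(i)]
\item For every nonempty open $U\Subset M$, we have $\max_{\overline U}f=\max_{\p U}f$ and $\min_{\overline U}f=\min_{\p U}f$.
\item For every open $\Omega\Subset M$ and every constant $\ve>0$, there are an $\ve$-perturbation $\tilde g$ equal to $g$ outside a compact set, a $\Ld$-elliptic operator $L$ on $(\Omega,\tilde g)$ and $u\in C^\infty(\Omega)$ such that $Lu=0$ and $|u-f|<\ve$ in $\Omega$.
\end{enumerate}
\end{thm}

\begin{cor}[Failure of the Harnack inequality]\label{cor-harnack}
Let $B$ be a ball of radius $1$ in the round sphere $S^n\subset\R^{n+1}$, centered on the equator $\{x_1=0\}$. There are smooth metrics $g_k$ on $S^n$ with $2$-positive curvature operator and $\Ric_{g_k}\geq(n-1-\frac1k)g_k$, converging to the round metric in $C^0\cap W^{2,q}$, and there are $\Ld$-elliptic operators $L_k$ on $(B,g_k)$ and $u_k\in C^\infty(B)$, such that
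\[
L_ku_k=0,\qquad 0<u_k<1,\qquad u_k\to\mathbf 1_{\{x_1>0\}}\ \text{ locally uniformly in }B\setminus\{x_1=0\}.
\]
\end{cor}

Thus there is no uniform Harnack inequality, $L^\epsilon$-estimate or modulus of continuity. For every $1<p<\infty$, the functions $u_k$ satisfy
\[
|\nabla u|^{p-2}\cM^-_{1,\Ld}(D^2u)\leq0\leq|\nabla u|^{p-2}\cM^+_{1,\Ld}(D^2u)
\]
in the viscosity sense. So the curvature hypothesis in \cite[Theorem 1.4 and Corollary 1.5]{Ki} cannot be replaced by a lower Ricci bound, for any $p$.

If a small source term is allowed, the maximum principle is lost too. In particular, no estimate $\sup_\Omega u\leq\sup_{\p\Omega}u+C\|Lu\|_{L^\infty(\Omega)}$ holds uniformly.

\begin{thm}[Failure of the ABP estimate]\label{thm-abp}
Let $(M^n,g)$ be compact, $f\in C(M)$ and $\ve>0$. There are an $\ve$-perturbation $\tilde g$, a $\Ld$-elliptic operator $L$ on $(M,\tilde g)$ and $u\in C^\infty(M)$ with $|Lu|\leq\ve$ and $|u-f|<\ve$.
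\end{thm}

Finally, the theory fails at large scales on a single manifold whose curvature tends to zero at infinity.

\begin{thm}[Failure of the Liouville theorem]\label{thm-liouville}
For every $\alpha\in(0,1)$, there is a smooth metric $\tilde g$ on $\R^n$ with $2$-positive curvature operator, and hence $\Ric_{\tilde g}>0$, such that
\[
(1-\alpha)g_{\R^n}\leq\tilde g\leq(1+\alpha)g_{\R^n},\qquad|\Rm_{\tilde g}|\leq C(1+|x|)^{-2+\alpha},
\]
and some $\Ld$-elliptic equation $Lu=0$ on $(\R^n,\tilde g)$ has a bounded nonconstant smooth solution.
\end{thm}

\begin{remark}
These statements are sharp in several respects.
\begin{enumerate}[(a)]
\item By \cite{Ca}, one cannot take $n=2$, and ``$2$-positive'' cannot be replaced by ``nonnegative''.
\item One cannot take $q=n/2$. The Christoffel symbols would then be bounded in $L^n$, and the Harnack inequality holds with a drift in $L^n$ \cite{Sa}.
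\item The decay in Theorem \ref{thm-liouville} cannot be quadratic. Otherwise the local Harnack inequality of \cite{WZ} could be chained along the spheres $\{|x|=R\}$, and the maximum principle would give the Liouville theorem.
\item $\Ld$ must grow with $n$. A $2$-positive curvature operator satisfies $\cM^-_{1,n-2}(R(e))\geq0$, so \cite{K} forces $\Ld>n-2$. We make no attempt to optimize $\Ld$.
\end{enumerate}
\end{remark}

Section \ref{sec-pre} contains an algebraic lemma and the construction of the radial bumps. In Section \ref{sec-model} we solve a Euclidean model problem by iteration, and in Section \ref{sec-metric} we realize the model by a perturbation of the metric. Section \ref{sec-sub} produces subsolutions on an arbitrary manifold. The results above are proved in Section \ref{sec-harnack}.

\section{Preliminary: curvature operators and radial bumps}\label{sec-pre}

The letter $C$ and the constants in $O(\cdot)$ depend only on $n$ and $q$, unless stated otherwise. We write $D$ and $D^2$ for Euclidean derivatives, $D_g^2$ for the Hessian of a metric $g$, and $B_r$ for the Euclidean ball centered at the origin.

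\subsection{Curvature operators}
For a symmetric form $Q$, let $|Q|$ be its operator norm and $\lmax(Q)$ its largest eigenvalue. Pucci's operators $\cM^+(Q)$ and $\cM^-(Q)$ are the maximum and the minimum of $\tr(AQ)$ over symmetric $A$ with $I\leq A\leq\Ld I$. Thus $\cM^-(Q)=-\cM^+(-Q)$, $\cM^+(Q)\geq\tr Q$, and
\begin{equation}\label{eq-pucci}
\cM^+(Q)\geq\Ld\lmax(Q)-n|Q|\qquad\text{if }\lmax(Q)\geq0 .
\end{equation}

The number $\fs(Q)$ is the minimum of the traces of $Q$ over two-dimensional subspaces. So $\fs$ is monotone, positively homogeneous and superadditive. If $\tilde g$ is an $\ve$-perturbation of $g$ and $e_1,\dots,e_n$ is $\tilde g$-orthonormal, it follows that
\[
\fs_{\tilde g}(\Rm_{\tilde g})\geq\fs_{\tilde g}(\Rm_g)-\ve,\qquad
\Ric_{\tilde g}(e_1,e_1)\geq\sum_{i\geq2}\Rm_g(e_1\wedge e_i,e_1\wedge e_i)-\frac{n-1}2\ve .
\]
Since $|\tilde g-g|\leq\ve$, this proves the assertion after Definition \ref{def-pert}.

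For symmetric forms $P,P'$ on $\R^n$, let $P\odot P'$ be their Kulkarni--Nomizu product,
\[
(P\odot P')(e_i\wedge e_j,e_k\wedge e_l)=P_{ik}P'_{jl}+P_{jl}P'_{ik}-P_{il}P'_{jk}-P_{jk}P'_{il}.
\]

\begin{lemma}\label{lem-algebra}
Let $C_0\geq1$, let $\theta>0$ be sufficiently small in terms of $n$ and $C_0$, and put $J=\operatorname{diag}(1,\dots,1,\theta)$. Let $S$ be a symmetric form on $\R^n$ whose restriction $S'$ to $\R^{n-1}$ satisfies $|S|\leq C_0\,\fs(S')$. Then
\[
\fs\big((JSJ)\odot J\big)\geq\frac\theta2\,\fs(S').
\]
\end{lemma}

\begin{proof}
We may assume $\fs(S')=1$, and we let constants depend on $C_0$. Split $\wedge^2\R^n=\wedge^2\R^{n-1}\oplus(\R^{n-1}\wedge e_n)$. On the first summand the form is $S'\odot I$. Its eigenvalues are the sums of pairs of eigenvalues of $S'$, so they are at least $1$. On the second summand the form is $\theta S'+\theta^2S_{nn}I$. The mixed entries are $O(\theta)$. By Young's inequality,
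\[
(JSJ)\odot J\ \geq\ \tfrac12I\oplus(\theta S'-C\theta^2I).
\]
The second block has size $n-1\geq2$, and for small $\theta$ it contains the two smallest eigenvalues of the right-hand side. Their sum is $\theta-2C\theta^2\geq\theta/2$.
\end{proof}

\subsection{Radial bumps}
Fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,\frac12]$, $\zeta=0$ on $[1,\infty)$ and $|\zeta'|\leq4$. Let $m_0=m_0(n)$ bound the cardinality of every $\frac1{10}$-separated subset of $B_2\subset\R^n$. For $N\geq256n$, put
\[
\phi(s)=e^{-N/(1-s)}\quad(0\leq s<1),\qquad\phi(s)=0\quad(s\geq1).
\]
On $[0,1)$ we have $\phi'=-N(1-s)^{-2}\phi$ and
$\frac12N^2(1-s)^{-4}\phi\leq\phi''\leq N^2(1-s)^{-4}\phi$. Hence
\begin{equation}\label{eq-phi1}
\frac{|\phi'(s)|}s\leq\frac{\phi''(s)}{4n}\qquad\text{for }s\geq\frac1{32}.
\end{equation}
Moreover, $\phi''\geq\frac12N^2e^{-32N/31}$ on $[0,\frac1{32}]$ and $\phi''\leq2N^2e^{-8N/7}$ on $[\frac18,1]$. So we can fix $N=N(n)$ such that
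\begin{equation}\label{eq-phi2}
\min_{[0,1/32]}\phi''\geq16\,m_0\max_{[1/8,1]}\phi''.
\end{equation}
The function $\phi(|x|)$ has a conical tip. We round it off at scale $\tau\in(0,1)$ by setting
\[
\phi_\tau(s)=\phi(s)+\zeta(s/\tau)\big(\phi(0)-\phi(s)\big).
\]
This function is constant on $[0,\tau/2]$, equals $\phi$ on $[\tau,\infty)$, and satisfies
\begin{equation}\label{eq-phi3}
\phi\leq\phi_\tau\leq\phi(0),\qquad|\phi_\tau'|\leq C,\qquad|\phi_\tau''(s)|+|\phi_\tau'(s)|/s\leq C/\tau .
\end{equation}

\begin{definition}
Let $K$ be a positive continuous function on $(M,g)$ and let $\kappa>0$. A $\frac1{20}$-Lipschitz function $\ell:M\to(0,\infty)$ is a \emph{$(K,\kappa)$-scale} if the following holds for each $x\in M$. The ball $B_{2\ell(x)}(x)$ is a normal coordinate ball, on which $K(x)/2\leq K\leq2K(x)$. In its normal coordinates at $x$, the metric $\ell(x)^{-2}g$ is within $\kappa$ of the Euclidean metric in $C^1(B_2)$.
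\end{definition}

These conditions hold whenever $\ell\leq\ell_0$, for some function $\ell_0$ which is locally bounded away from zero. The function $x\mapsto\inf_y\{\ell_0(y)+d(x,y)/20\}$ is positive, $\frac1{20}$-Lipschitz and at most $\ell_0$. So scales exist below any prescribed function which is locally bounded away from zero.

The next lemma raises the Laplacian on a given set, except in small balls. In those balls it gives radial convexity outside an arbitrarily small core.

\begin{lemma}\label{lem-net}
Let $E\subset M$ be closed and let $\ell$ be a $(K,\kappa)$-scale, with $\kappa$ small in terms of $n$. There are points $x_i\in E$ such that, with $\ell_i=\ell(x_i)$ and $d_i=d(\cdot,x_i)$, the balls $B_{\ell_i}(x_i)$ form a locally finite family, the balls $B_{\ell_i/8}(x_i)$ are disjoint, and the following holds. For every $\tau\in(0,\frac1{32}]$ there is $b\in C^\infty(M)$, vanishing outside $\bigcup_iB_{\ell_i}(x_i)$, such that
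\begin{enumerate}[(a)]
\item $|b|\leq CK\ell^2$, $|\nabla b|\leq CK\ell$ and $|D^2_gb|\leq CK/\tau$;
\item outside $\bigcup_iB_{\ell_i/32}(x_i)$, we have $\Delta b\geq K\mathbf 1_E$;
\item $D^2_gb(\nabla d_i,\nabla d_i)\geq K$ wherever $\tau\ell_i\leq d_i\leq\ell_i/32$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a maximal subset $\{x_i\}$ of $E$ with $d(x_i,x_j)\geq(\ell_i+\ell_j)/8$ for $i\neq j$. By maximality and the Lipschitz bound, the balls $B_{\ell_i/2}(x_i)$ cover $E$. The centers of those balls $B_{\ell_i}(x_i)$ which meet $B_{\ell(x)/2}(x)$ lie in $B_{2\ell(x)}(x)$ and are $\ell(x)/5$-separated. So there are at most $m_0$ of them. Define
\[
b=C_1\sum_iK(x_i)\,b_i,\qquad b_i=\ell_i^2\,\phi_\tau(d_i/\ell_i),
\]
with $C_1=C_1(n)$ large. Since $\kappa$ is small, $|D_g^2d_i|\leq2/d_i$ in $B_{\ell_i}(x_i)$, and (a) follows from \eqref{eq-phi3}.

Where $s=d_i/\ell_i\geq\frac1{32}$, \eqref{eq-phi1} gives $\Delta b_i\geq\frac12\phi''(s)$ and $|D^2_gb_i|\leq2\phi''(s)$. As $\phi''$ has a positive minimum on $[0,\frac12]$, this proves (b).

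Where $\tau\ell_i\leq d_i\leq\ell_i/32$, we have $d_j\geq\ell_j/8$ for all $j\neq i$. By \eqref{eq-phi2},
\[
D^2_gb(\nabla d_i,\nabla d_i)\geq C_1K\Big(\tfrac12\min_{[0,1/32]}\phi''-4m_0\max_{[1/8,1]}\phi''\Big)\geq\tfrac14C_1K\min_{[0,1/32]}\phi'',
\]
which proves (c).
\end{proof}

We shall also use a fixed radial function $V(x)=C_2\phi_{1/32}(|x|)$ on $\R^n$. Let $V''$ denote its second radial derivative, and choose $C_2$ so that $V''\geq6n$ for $\frac1{32}\leq|x|\leq\frac12$. By \eqref{eq-phi1},
\begin{equation}\label{eq-V1}
|DV|+|D^2V|\leq2V''\qquad\text{for }|x|\geq\tfrac1{32}.
\end{equation}
For $\frac1{32}\leq|x|\leq\frac12$, the same inequality gives
\begin{equation}\label{eq-V2}
\Delta V\geq3n,\qquad D^2V(\xi,\xi)\geq3\quad\text{if }|\xi|=1\text{ and }|\langle\xi,x\rangle|\geq|x|/2 .
\end{equation}

\section{A self-similar model}\label{sec-model}

Write $x=(y,t)\in\R^{n-1}\times\R$ and put
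\[
\cS\Phi=\fs(D_y^2\Phi).
\]
For $n=3$ this is the Laplacian in the two $y$-variables. In Section \ref{sec-metric}, a function $\Phi$ will define a perturbation of the metric. The quantity $\cS\Phi$ will control its curvature from below, and $-\p_e\Phi\,dt^2$ will be its effect on the Hessian of a function with gradient close to $e\in\R^{n-1}$. The aim of this section is the following statement.

\begin{prop}\label{prop-model}
There is $C_0=C_0(n,q)\geq1$ with the following property. For every integer $k\geq1$ there are $\Phi\in C_c^\infty(B_{1/2})$ and functions $w_e\in C^\infty(\R^n)$, one for each unit vector $e\in\R^{n-1}$, such that
\begin{enumerate}[(a)]
\item $w_e=V$ outside $B_{1/2}$, and $|w_e|+|Dw_e|\leq C_0$;
\item in $B_{1/2}$,
\[
1+|D^2w_e|+|D\Phi|\leq C_0\,\lmax\big(D^2w_e-\p_e\Phi\,dt^2\big);
\]
\item $\|\Phi\|_{L^\infty}+\|\Phi\|_{W^{2,q}}\leq C_02^{-k}$ and $\|\Phi\|_{C^2}\leq C_0^k$;
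\item at each point, at least one of the following holds:
\[
|D\Phi|+|D^2\Phi|\leq C_02^{-k},\qquad\qquad|D^2\Phi|+2^k|D\Phi|^2\leq C_0\,\cS\Phi .
\]
\end{enumerate}
\end{prop}

It is essential that $C_0$ does not depend on $k$, and that one function $\Phi$ serves for all $e$.

\subsection{The branching step}
Put $c_0=2^{-11}$. For $0<\delta\leq\frac1{16}$, let $G_\delta$ be the smooth radial function on $\R^{n-1}$ which vanishes for $r=|y|\geq\frac18$ and has radial derivative
\[
G_\delta'(r)=2c_0\,\zeta(8r)\,\frac r{r^2+\delta^2}.
\]
The sum of a pair of eigenvalues of $D^2G_\delta$ is either $2G_\delta'/r\geq0$ or
\[
G_\delta''+\frac{G_\delta'}r=2c_0\left(\zeta(8r)\frac{2\delta^2}{(r^2+\delta^2)^2}+8\zeta'(8r)\frac r{r^2+\delta^2}\right).
\]
Since $\zeta'(8r)=0$ for $r\leq\frac1{16}$, we obtain
\begin{equation}\label{eq-G}
\cS G_\delta\geq-\tfrac12\ \text{ on }\R^{n-1},\qquad\cS G_\delta\geq c_0\delta^{-2}\ \text{ for }|y|\leq\delta,\qquad G_\delta'(\delta)=c_0/\delta .
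\end{equation}

\begin{lemma}\label{lem-branch}
There are $\rho>0$, disjoint balls $B_\rho(x_1),\dots,B_\rho(x_m)\subset B_{1/4}$, and functions $W\in C^\infty(\R^n)$ and $F\in C_c^\infty(B_{1/2})$, all depending only on $n$ and $q$, such that $T:=c_0/(2\rho)\geq2$, $m\rho^{n-2q}\leq1$, and
\begin{enumerate}[(a)]
\item $W=V$ outside $B_{1/2}$, and $|D^2W|\leq T/2$ everywhere;
\item $\lmax(D^2W)\geq3$ in $B_{1/2}\setminus\bigcup_iB_\rho(x_i)$;
\item $D^2W(\xi,\xi)\geq3$ in $B_\rho(x_i)\setminus B_{\rho/2}(x_i)$, where $\xi=(x-x_i)/|x-x_i|$;
\item $\cS F\geq-\frac12$ everywhere, and $\cS F\geq c_0\rho^{-2}$ in each $B_\rho(x_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem-net} in $\R^n$ with $E=\overline B_{1/32}$ and the constant $K=n\|D^2V\|_{L^\infty}+3n$. Use a constant scale $\ell\leq\frac18$ such that $2CK\ell\leq c_0/8$, where $C$ is the constant in part (a) of that lemma. This gives finitely many points $x_i=(y_i,t_i)$, $i=1,\dots,m$. After rotating the configuration, we may assume that the $t_i$ are distinct.

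Only now do we choose $\rho$. We take it so small that
\[
\rho\leq\frac\ell{32},\qquad4\rho<\min_{i\neq j}|t_i-t_j|,\qquad m\rho^{n-2q}\leq1,\qquad T\geq2+4\|D^2V\|_{L^\infty}.
\]
Let $b$ correspond to $\tau=\rho/(2\ell)$, and set $W=V+b$. Then $|D^2b|\leq2CK\ell/\rho\leq T/4$, which gives (a). In $B_{1/2}\setminus\bigcup_iB_{\ell/32}(x_i)$ we have $\Delta W\geq3n$, by Lemma \ref{lem-net}(b), the choice of $K$ and \eqref{eq-V2}. In $B_{\ell/32}(x_i)\setminus B_{\rho/2}(x_i)$, Lemma \ref{lem-net}(c) gives $D^2W(\xi,\xi)\geq K-|D^2V|\geq3$. This proves (b) and (c).

Finally, set
\[
F(y,t)=\sum_{i=1}^m\zeta\left(\frac{|t-t_i|}{2\rho}\right)G_\rho(y-y_i).
\]
For each $t$, at most one term is nonzero. So (d) follows from \eqref{eq-G}.
\end{proof}

\subsection{The last step}
The next lemma leaves no exceptional ball. It is the only place where the term $\p_e\Phi\,dt^2$ helps us.

\begin{lemma}\label{lem-last}
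Let $\mu>0$. There are $F^*\in C_c^\infty(B_{1/2})$ with $\cS F^*\geq-\frac12$ and, for each unit vector $e\in\R^{n-1}$, a smooth function $W_e^*$ equal to $V$ outside $B_{1/2}$, such that
\[
\lmax\big(D^2W_e^*-\mu\,\p_eF^*\,dt^2\big)\geq3\quad\text{in }B_{1/2}.
\]
The $C^2$ norms of $F^*$ and $W_e^*$ are bounded in terms of $n$ and $\mu$.
\end{lemma}

\begin{proof}
For constants $C_3$ and $0<\tau\leq\delta\leq\frac1{100}$, set
\begin{gather*}
F^*=\zeta(8|t|)\,G_\delta(y),\qquad W_e^*=V+C_3\,\chi(t)\psi(y),\\
\chi(t)=\phi_{1/4}(4|t|),\qquad\psi(y)=\phi_\tau(4|y+\delta e|).
\end{gather*}
Then $\chi\psi$ is supported in $B_{1/2}$, $F^*$ is supported in $Q=\{|y|\leq\frac18,\ |t|\leq\frac18\}$, and $\cS F^*\geq-\frac12$. Both $\chi$ and $\psi$ are nonnegative. We have $\chi''\geq0$ for $|t|\geq\frac1{16}$. Where $4|y+\delta e|\geq\tau$, the function $\psi$ is convex in the direction $\nu=(y+\delta e)/|y+\delta e|$.

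We choose the constants in the following order. First, take $C_3$ with
\[
16\,C_3\,\phi(\tfrac12)\min_{[0,3/4]}\phi''\geq3+\|D^2V\|_{L^\infty}.
\]
Since $\psi\leq\phi(0)$, we have $|\p_t^2W_e^*|\leq C_4$ with $C_4$ independent of $\delta$ and $\tau$. Next, take $\delta$ with $\mu c_0/(2\delta)\geq C_4+3$. By \eqref{eq-G}, $-\p_eG_\delta(-\delta e)=c_0/\delta$. So we can finally take $\tau$ such that
\begin{equation}\label{eq-force}
-\p_eG_\delta(y)\geq\frac{c_0}{2\delta}\qquad\text{whenever }4|y+\delta e|<\tau .
\end{equation}
By rotational symmetry, these choices do not depend on $e$.

Let $H=D^2W_e^*-\mu\p_eF^*dt^2$ at a point $x=(y,t)\in B_{1/2}$.

\emph{Case 1: $x\notin Q$.} Here $\p_eF^*=0$. If $|t|\geq|y|$, then $|t|>\frac18$, and $H(\p_t,\p_t)\geq\p_t^2V\geq3$ by \eqref{eq-V2}. If $|y|>|t|$, then $|y|>\frac18$ and $\langle\nu,x\rangle\geq|y|-2\delta\geq|x|/2$. So $H(\nu,\nu)\geq D^2V(\nu,\nu)\geq3$.

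\emph{Case 2: $x\in Q$ and $4|y+\delta e|\geq\tau$.} We have $dt(\nu)=0$, $\chi\geq\phi(\frac12)$ and $4|y+\delta e|\leq\frac34$. The choice of $C_3$ gives $H(\nu,\nu)\geq3$.

\emph{Case 3: $x\in Q$ and $4|y+\delta e|<\tau$.} Here $-\p_eF^*\geq0$ by \eqref{eq-force}. If $|t|\geq\frac1{16}$, then $|t|\geq|y|$, and $H(\p_t,\p_t)\geq\p_t^2V\geq3$ as in Case 1. If $|t|<\frac1{16}$, then $\zeta(8|t|)=1$, and $H(\p_t,\p_t)\geq-C_4+\mu c_0/(2\delta)\geq3$.
\end{proof}

\subsection{Iteration}

\begin{proof}[Proof of Proposition \ref{prop-model}]
Take the objects of Lemma \ref{lem-branch}, and apply Lemma \ref{lem-last} with $\mu=(2\|DF\|_{L^\infty})^{-1}$. For a ball $B=B_r(x_0)$, let $\pi_B(x)=(x-x_0)/r$ and $\frac12B=B_{r/2}(x_0)$. Define generations of balls by
\[
\cB_0=\{B_1\},\qquad\cB_{j+1}=\{\pi_B^{-1}(B_\rho(x_i)):B\in\cB_j,\ 1\leq i\leq m\}.
\]
Thus $\cB_j$ consists of $m^j$ disjoint balls of radius $\rho^j$, and the children of $B$ lie in $\frac12B$. Let $(W_j,F_j)=(W,F)$ for $j<k$ and $(W_k,F_k)=(W_e^*,F^*)$. Set
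\[
w_e=\sum_{j=0}^kT^j\rho^{2j}\sum_{B\in\cB_j}W_j\circ\pi_B,\qquad
\Phi=\mu2^{-k}\sum_{j=0}^kc_0^j\sum_{B\in\cB_j}F_j\circ\pi_B .
\]
Put $H_j=\mu2^{-k}c_0^j\rho^{-2j}$, and recall that $c_0/\rho=2T$. On a ball of $\cB_j$, the $j$-th term of $w_e$ has Hessian $T^jD^2W_j$. The $j$-th term of $\Phi$ has gradient $\mu2^{j-k}T^jDF_j$ and Hessian $H_jD^2F_j$. Here and below, we omit the composition with $\pi_B$.

Part (a) holds because $T\rho=c_0/2<1$. The $L^\infty$ and $C^2$ bounds in (c) are immediate. Since $m\rho^n\leq\rho^{2q}$,
\[
\|\Phi\|_{W^{2,q}}\leq C\sum_jH_j(m\rho^n)^{j/q}\leq C2^{-k}\sum_jc_0^j\leq C2^{-k}.
\]

Now fix $x\in B_{1/2}$. Let $j\leq k$ be the largest index such that $x\in\frac12B$ for some $B\in\cB_j$. At $x$, only the generations $i\leq j$ contribute to $\Phi$ and its derivatives. For $w_e$ there is one further term if $j<k$ and $x\in B'\setminus\frac12B'$ for some $B'\in\cB_{j+1}$. At $x$, this term agrees to second order with a positive multiple of $V\circ\pi_{B'}$.

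To prove (b), note that the generations $i<j$ contribute to $D^2w_e$ a matrix of norm at most
\[
\sum_{i<j}T^i\cdot\frac T2\leq T^j.
\]
By the choice of $\mu$, the generations $i\leq\min(j,k-1)$ contribute to $D\Phi$ a vector of norm at most $\frac12\sum_{i\leq j}T^i\leq T^j$. We claim that the sum of the remaining terms of $D^2w_e-\p_e\Phi\,dt^2$ has an eigenvalue at least $3T^j$.
\begin{itemize}
\item If $j=k$, this sum is $T^k(D^2W_e^*-\mu\p_eF^*dt^2)$, and Lemma \ref{lem-last} applies.
\item If $j<k$ and $x$ lies in no ball of $\cB_{j+1}$, it is $T^jD^2W$, and Lemma \ref{lem-branch}(b) applies.
\item If $j<k$ and $x\in B'\setminus\frac12B'$ with $B'\in\cB_{j+1}$, we test in the radial direction of $B'$. The $j$-th term gives at least $3T^j$ by Lemma \ref{lem-branch}(c), and the next term is nonnegative because $V''\geq0$.
\end{itemize}
Hence $\lmax(D^2w_e-\p_e\Phi\,dt^2)\geq T^j$ at $x$. Since $1+|D^2w_e|+|D\Phi|\leq CT^j$ there, (b) follows.

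It remains to prove (d). Outside $B_{1/2}$, and at points with $j=0$, the first alternative holds. Let $j\geq1$. For each $i<j$ the point $x$ lies in a ball of $\cB_{i+1}$. So by Lemma \ref{lem-branch}(d), the $i$-th term of $\Phi$ has $\cS\geq H_ic_0\rho^{-2}=H_{i+1}$. The $j$-th term has $\cS\geq-H_j/2$. Superadditivity gives
\[
\cS\Phi(x)\geq H_j/2 .
\]
Summing geometric series, we find $|D^2\Phi(x)|\leq CH_j$ and $|D\Phi(x)|\leq CH_j\rho^j$. Since $H_j\rho^{2j}\leq\mu2^{-k}$, it follows that $|D\Phi(x)|^2\leq C2^{-k}H_j$. This is the second alternative.
\end{proof}

\section{Perturbation of the metric}\label{sec-metric}

We stretch the model in the last variable, so that $t$-derivatives of $\Phi$ have little effect on the curvature. For small constants $\theta,a>0$, let
\[
J=\operatorname{diag}(1,\dots,1,\theta),\qquad\cE=\{z\in\R^n:|Jz|<\tfrac12\}.
\]
With $\Phi$ and $w_e$ given by Proposition \ref{prop-model} for an integer $k$, define
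\begin{equation}\label{eq-h}
h_k=-2a\theta\,\Phi(Jz)\,\big(dz_1^2+\dots+dz_{n-1}^2+\theta\,dz_n^2\big).
\end{equation}
This tensor has compact support in the ellipsoid $\cE$.

\begin{prop}\label{prop-local}
There are $\theta,a\in(0,1)$ and $k_0,\Ld_0,C\geq1$, depending only on $n$ and $q$, with the following property. Let $g$ be a smooth metric on $\cE$ with $\|g-g_{\R^n}\|_{C^1}\leq a^2$, let $k\geq k_0$ and $\Ld\geq\Ld_0$, and put $\tilde g=g+h_k$.
\begin{enumerate}[(a)]
\item $\tilde g$ is a metric, $\fs_{\tilde g}(\Rm_{\tilde g}-\Rm_g)\geq-C2^{-k/2}$, and $|\Rm_{\tilde g}-\Rm_g|\leq C^k$.
\item Let $e\in\R^{n-1}$ be a unit vector, and let $v$ be smooth with $|Dv-e|+|D_g^2v|\leq a^2$ in $\cE$. Then $u(z)=v(z)+a\,w_e(Jz)$ satisfies
\[
\cM^+(D^2_{\tilde g}u)>0\quad\text{in }(\cE,\tilde g).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\theta\leq1/(12C_0)$ such that Lemma \ref{lem-algebra} holds with the constant $C_0$ of Proposition \ref{prop-model}. We next choose $a$, and then $k_0$ and $\Ld_0$. The implied constants in the error terms below do not depend on these three parameters. Derivatives of $\Phi$ and $w_e$ are evaluated at $Jz$. Note that $\tilde g=g_{\R^n}+O(a)$, so $\tilde g$ is a metric for small $a$.

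(a) In coordinates, the covariant curvature tensor is the sum of two parts. One is linear in the second derivatives of the metric and has constant coefficients. The other is quadratic in the first derivatives, with coefficients given by the inverse metric. On a tensor $h$, the linear part is
\[
(e_i\wedge e_j,e_l\wedge e_m)\mapsto-\tfrac12\left(\p_i\p_lh_{jm}+\p_j\p_mh_{il}-\p_i\p_mh_{jl}-\p_j\p_lh_{im}\right).
\]
Therefore
\begin{equation}\label{eq-curv}
\Rm_{\tilde g}-\Rm_g=a\theta\,(JD^2\Phi J)\odot J+O\big(|\Phi|+|D\Phi|+|D\Phi|^2\big).
\end{equation}
The upper bound follows from Proposition \ref{prop-model}(c). At a point where the first alternative of Proposition \ref{prop-model}(d) holds, the right-hand side of \eqref{eq-curv} is $O(2^{-k})$.

Suppose that the second alternative holds, so that in particular $\cS\Phi\geq0$. The main term in \eqref{eq-curv} has norm at most $Ca\,\cS\Phi$. By Lemma \ref{lem-algebra}, it satisfies $\fs\geq\frac12a\theta^2\cS\Phi$ with respect to the Euclidean metric. Passing to $\tilde g$ changes its eigenvalues by $O(a^2\cS\Phi)$. So it satisfies $\fs_{\tilde g}\geq\frac14a\theta^2\cS\Phi$ if $a$ is small. Since $|D\Phi|\leq2^{-k/2}+2^{k/2}|D\Phi|^2$, the error term is at most $C2^{-k/2}(1+\cS\Phi)$. This proves (a) once $C2^{-k_0/2}\leq\frac14a\theta^2$.

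(b) Write $h=h_k$. The Christoffel symbols satisfy $\Gamma=O(a^2)$ and
\[
\tilde\Gamma_{ij}^l-\Gamma_{ij}^l=\tfrac12\tilde g^{lm}(\p_ih_{jm}+\p_jh_{im}-\p_mh_{ij})+O(a^2).
\]
Also $\tilde g^{lm}\p_lu=e^m+O(a)$ by Proposition \ref{prop-model}(a), and $|Dh|\leq Ca|D\Phi|$. Hence
\[
(D^2_{\tilde g}u)_{ij}=a(JD^2w_eJ)_{ij}-\tfrac12(\p_ih_{jm}+\p_jh_{im}-\p_mh_{ij})e^m+O\big(a^2(1+|D\Phi|)\big).
\]
Since $Je=e$, the middle term, with its sign, is the matrix
\[
a\theta\big(JD\Phi\otimes e+e\otimes JD\Phi-\p_e\Phi\,J\big)
=aJ\big(\theta D\Phi\otimes e+\theta e\otimes D\Phi-\p_e\Phi\,\theta J^{-1}\big)J .
\]
Now $\theta J^{-1}=dt^2+\theta\,dy^2$. So $D^2_{\tilde g}u=aJHJ$, where
\[
\big|H-(D^2w_e-\p_e\Phi\,dt^2)\big|\leq(3\theta+Ca\theta^{-2})(1+|D\Phi|).
\]
Let $P=\lmax(D^2w_e-\p_e\Phi\,dt^2)$. By Proposition \ref{prop-model}(b), $P>0$ and the right-hand side is at most $P/2$ if $a$ is small. Thus $\lmax(H)\geq P/2$ and $|H|\leq(C_0+1)P$. With respect to $\tilde g$, it follows that
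\[
\lmax(D^2_{\tilde g}u)\geq\tfrac14a\theta^2P,\qquad|D^2_{\tilde g}u|\leq2a(C_0+1)P .
\]
By \eqref{eq-pucci}, (b) holds with any $\Ld_0>8n(C_0+1)\theta^{-2}$.
\end{proof}

From now on $\theta$, $a$ and $k_0$ are fixed, and constants may depend on them.

\section{Subsolutions on Riemannian manifolds}\label{sec-sub}

To obtain solutions, we need a subsolution and a supersolution for the same metric. We therefore treat two functions at once. Their gradients at a point lie in a common hyperplane because $n\geq3$.

\begin{thm}\label{thm-sub}
Let $\Ld$ be sufficiently large in terms of $n$ and $q$. Let $Z$ be a closed subset of $(M^n,g)$, let $\beta\geq0$ be a constant, and let $f_+,f_-\in C^\infty(M)$. Assume that
\begin{equation}\label{eq-crit}
\min(\Delta f_+,\Delta f_-)>-\beta\quad\text{at each point of $Z$ where $\nabla f_+=0$ or $\nabla f_-=0$.}
\end{equation}
Then for every positive continuous function $\ve$, there are an $\ve$-perturbation $\tilde g$ and $u_\pm\in C^\infty(M)$ such that
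\[
|u_\pm-f_\pm|<\ve\ \text{ in }M,\qquad\cM^+(D^2_{\tilde g}u_\pm)>-\beta\ \text{ on }Z .
\]
If $Z$ is compact, then $\tilde g=g$ outside a compact set.
\end{thm}

\begin{proof}
\emph{Step 1: the construction.} The set
\[
E=\{x\in Z:\min(\Delta f_+,\Delta f_-)\leq-\beta\}
\]
is closed, and neither gradient vanishes on it. Choose a continuous function
\begin{equation}\label{eq-K}
K>2n\left(|D_g^2f_+|+|D_g^2f_-|\right).
\end{equation}
Let $\kappa=\kappa(n,q)$ be small. Choose a $(K,\kappa)$-scale $\ell$ such that, for $x\in E$ and both signs,
\begin{equation}\label{eq-ell}
K(x)\ell(x)\leq\kappa|\nabla f_\pm(x)|,\qquad\ell(x)|\nabla f_\pm(x)|\leq\kappa\inf_{B_{\ell(x)}(x)}\ve .
\end{equation}
Let $x_i$ and $b$ be given by Lemma \ref{lem-net} with $\tau=\theta/64$, and put $r_i=\theta\ell_i/32$.

Identify $T_{x_i}M$ isometrically with $\R^n$ in such a way that
\[
\nabla f_\pm(x_i)=p_i^\pm e_i^\pm,\qquad p_i^\pm>0,\quad e_i^\pm\in\R^{n-1},\quad|e_i^\pm|=1 .
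\]
Near $x_i$ we use the coordinates $z\mapsto\exp_{x_i}(r_iz)$. Let $\cE_i$ be the image of $\cE$. It contains $B_{\tau\ell_i}(x_i)$, and the image of $\{|Jz|<1\}$ is contained in $B_{\ell_i/32}(x_i)$. For integers $k_i\geq k_0$, define
\[
\tilde g=g+\sum_ir_i^2\,h_{k_i},\qquad u_\pm=f_\pm+b+\sum_ia\,r_i\,p_i^\pm\,w_{e_i^\pm}(Jz).
\]
The $i$-th terms are written in the $i$-th chart, use the model with $k=k_i$, and are extended by zero. The sums are locally finite and smooth, and they are finite if $Z$ is compact. In $B_{\ell_i}(x_i)$ we have $|b|\leq CK(x_i)\ell_i^2$, and the $i$-th term of the last sum is at most $C\ell_ip_i^\pm$. So \eqref{eq-ell} gives $|u_\pm-f_\pm|\leq C\kappa\ve<\ve$.

\emph{Step 2: the differential inequality.} We drop the sign $\pm$ and consider three regions.

In $\cE_i$, put $\hat g=r_i^{-2}g$ and $v=(f+b)/(r_ip_i)$. In the $z$-coordinates, $\hat g$ is within $\kappa$ of the Euclidean metric in $C^1$. By Lemma \ref{lem-net}(a), \eqref{eq-K} and \eqref{eq-ell},
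\[
|Dv(0)-e_i|+\sup_{\cE}|D^2_{\hat g}v|\leq CK(x_i)\ell_i/p_i\leq C\kappa .
\]
Integrating along rays, we get $|Dv-e_i|\leq C\kappa$ in $\cE$. For small $\kappa$, Proposition \ref{prop-local} applies to $\hat g$ and $v$. After scaling back, it gives $\cM^+(D^2_{\tilde g}u)>0$ in $\cE_i$.

Near each point of $B_{\ell_i/32}(x_i)\setminus\cE_i$ we have $\tilde g=g$. Let $\xi=\nabla d_i$. By Lemma \ref{lem-net}(a),(c) and \eqref{eq-K},
\[
D_g^2(f+b)(\xi,\xi)\geq K/2,\qquad|D_g^2(f+b)|\leq CK .
\]
In this region the remaining term of $u$ is a positive multiple of $Y(z)=V(Jz)$, with $|Jz|\geq\frac12$. Radial geodesics are rays in the $z$-coordinates, and $J$ maps rays to rays. Therefore $D_g^2Y(\xi,\xi)\geq r_i^{-2}\theta^2V''$, while $|D_g^2Y|\leq Cr_i^{-2}V''$ by \eqref{eq-V1}. Adding the two contributions, we find
\[
D_g^2u(\xi,\xi)>0,\qquad|D_g^2u|\leq C\,D_g^2u(\xi,\xi).
\]
By \eqref{eq-pucci}, $\cM^+(D_g^2u)>0$ if $\Ld>nC$. This condition and $\Ld\geq\Ld_0$ fix $\Ld$.

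On $Z\setminus\bigcup_iB_{\ell_i/32}(x_i)$, Lemma \ref{lem-net}(b) gives
\[
\cM^+(D^2_{\tilde g}u)\geq\Delta f+\Delta b\geq\Delta f+K\mathbf 1_E.
\]
This is positive on $E$ by \eqref{eq-K}, and it exceeds $-\beta$ on $Z\setminus E$ by the definition of $E$.

\emph{Step 3: the choice of $k_i$.} Steps 1 and 2 are valid for all $k_i\geq k_0$. By Propositions \ref{prop-model}(c) and \ref{prop-local}(a), we have in $\cE_i$
\begin{equation}\label{eq-quant}
\begin{gathered}
|\tilde g-g|\leq C_*2^{-k_i},\qquad|\Rm_{\tilde g}-\Rm_g|\leq\ell_i^{-2}C_*^{k_i},\\
\fs_{\tilde g}(\Rm_{\tilde g}-\Rm_g)\geq-C_*\ell_i^{-2}2^{-k_i/2},
\end{gathered}
\end{equation}
where $C_*=C_*(n,q)$. Moreover, $\|\tilde g-g\|_{W^{2,q}(\cE_i)}\to0$ as $k_i\to\infty$. Number the points by $i=1,2,\dots$. Take $k_i$ so large that the two pointwise conditions of Definition \ref{def-pert} hold in $\cE_i$, and $\cE_i$ contributes at most $2^{-i}$ to the integral there.
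\end{proof}

\section{Failure of the Harnack inequality}\label{sec-harnack}

We first place a solution between a subsolution and a supersolution. For this we use standard facts about a $\Ld$-elliptic operator $L$ with H\"older continuous coefficients, on a smooth compact domain $\overline D$ of a \emph{fixed} smooth manifold \cite[Chapters 6 and 9]{GT}. The problem $Lu-u=F$ with smooth boundary data and $F\in C^\gamma$ has a unique solution, which satisfies the Schauder estimates. By the Krylov--Safonov estimates, this solution is bounded in some $C^{\gamma_0}(\overline D)$ in terms of $\|F\|_{L^\infty}$ and the boundary data. Neither $\gamma_0$ nor the bound depends on the modulus of continuity of the coefficients. The corresponding interior estimates hold as well.

\begin{lemma}\label{lem-sandwich}
Let $\beta\geq0$, and let $\underline u<\overline u$ be smooth functions on $(M,g)$ with $\cM^+(D_g^2\underline u)>-\beta$ and $\cM^-(D_g^2\overline u)<\beta$. Then there are a $\Ld$-elliptic operator $L$ and $u\in C^\infty(M)$ such that $\underline u\leq u\leq\overline u$ and $|Lu|\leq\beta$.
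\end{lemma}

\begin{proof}
Using local orthonormal frames and a partition of unity, we find $\Ld$-elliptic operators $L_0,L_1$ with $L_0\underline u>-\beta$ and $L_1\overline u<\beta$. For a function $\vartheta$ with values in $[0,1]$, put $L_\vartheta=(1-\vartheta)L_0+\vartheta L_1$.

Let $D\Subset M$ be a smooth domain, with $D=M$ if $M$ is compact, and fix $0<\gamma<\gamma_0$. Given $v\in C^\gamma(\overline D)$, let $\vartheta$ be the truncation of $(v-\underline u)/(\overline u-\underline u)$ to $[0,1]$. Solve
\[
L_\vartheta u-u=(2\vartheta-1)\beta-(1-\vartheta)\underline u-\vartheta\overline u\ \text{ in }D,\qquad u=\underline u\ \text{ on }\p D .
\]
The map $v\mapsto u$ is continuous on $C^\gamma(\overline D)$, and its image is bounded in $C^{\gamma_0}(\overline D)$. By Schauder's theorem it has a fixed point $u$.

Where $u<\underline u$, we have $\vartheta=0$ and $L_0u=-\beta+u-\underline u<L_0\underline u$. So $u-\underline u$ has no negative minimum. Likewise $u-\overline u$ has no positive maximum. Thus $\underline u\leq u\leq\overline u$, the truncation is inactive, and
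\begin{equation}\label{eq-quasi}
L_\vartheta u=(2\vartheta-1)\beta,\qquad\vartheta=\frac{u-\underline u}{\overline u-\underline u}.
\end{equation}
The coefficients of this equation are smooth functions of $(x,u)$. The interior Krylov--Safonov and Schauder estimates show that $u$ is smooth, and bound all its derivatives on compact sets independently of $D$. If $M$ is noncompact, we exhaust it and pass to a subsequence, obtaining a solution of \eqref{eq-quasi} on $M$. Take $L=L_\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-flex}]
Choose a smooth function $\ve_1$ with $0<\ve_1<\ve/2$ and $|\nabla\ve_1|<|\nabla f|$. For instance, sum a locally finite partition of unity with sufficiently small positive coefficients. The functions $f_\pm=\pm f-\ve_1$ have no critical points. Apply Theorem \ref{thm-sub} with $Z=M$, $\beta=0$ and $\ve_1$ in place of $\ve$. Then
\[
f-\ve<u_+<f<-u_-<f+\ve .
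\]
Now apply Lemma \ref{lem-sandwich} on $(M,\tilde g)$ with $\underline u=u_+$ and $\overline u=-u_-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-abp}]
Take a Morse function $f_1$ with $|f_1-f|<\ve/4$. Let $\chi$ be a diffeomorphism of $\R$ with $\chi'>0$, within $\ve/4$ of the identity, and put $f_0=\chi\circ f_1$. The critical points of $f_0$ are those of $f_1$, and there $\Delta f_0=\chi'(f_1)\Delta f_1$. We choose $\chi'$ so small at the finitely many critical values that $|\Delta f_0|<\ve$ at these points. Then $f_\pm=\pm f_0-\ve/4$ satisfy \eqref{eq-crit} with $Z=M$ and $\beta=\ve$. Apply Theorem \ref{thm-sub} with accuracy $\ve/4$, and then Lemma \ref{lem-sandwich} to $u_+<-u_-$.
\end{proof}

For Theorem \ref{thm-char}, we need to convert the maximum principle into condition \eqref{eq-crit}.

\begin{lemma}\label{lem-max}
Let $M$ be noncompact, and let $f\in C(M)$ satisfy $\max_{\overline U}f=\max_{\p U}f$ for all nonempty open $U\Subset M$. Let $Z$ be compact and $\sigma>0$. Then there is $f_0\in C^\infty(M)$ such that $|f_0-f|<2\sigma$ on $Z$, and $\Delta f_0>0$ at every critical point of $f_0$ in $Z$.
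\end{lemma}

\begin{proof}
For $x\in Z$, let $U_x$ be the component of $\{f>f(x)-\sigma\}$ containing $x$. It is not relatively compact, since $f=f(x)-\sigma$ on $\p U_x$. So it contains a point $x'\notin Z$. Take a connected smooth domain $D\Subset U_x$ containing $x$ and $x'$. Let $G$ be its Dirichlet Green function with pole $x'$, extended by zero. Let $\chi$ be smooth, convex and nondecreasing, with $\chi=0$ near $0$ and $\chi(G(x))>1$. Then $s_x=\chi\circ G$ is smooth, nonnegative and subharmonic near $Z$. It vanishes outside $U_x$, and $s_x(x)>1$.

Cover $Z$ by finitely many of the open sets $\{s_{x_i}>1,\ f<f(x_i)+\sigma\}$. Take a function $s_0>0$ with $\Delta s_0>0$ near $Z$, by solving a Poisson equation on a larger domain. For $\eta>0$, define near $Z$
\[
f_0=\eta\log S,\qquad S=e^{\min_Zf/\eta}s_0+\sum_ie^{f(x_i)/\eta}s_{x_i}.
\]
The covering property gives $f_0>f-\sigma$ on $Z$. Since $f(x_i)<f+\sigma$ wherever $s_{x_i}\neq0$, we also have $f_0\leq f+\sigma+\eta\log(s_0+\sum_is_{x_i})$ on $Z$. This is less than $f+2\sigma$ for small $\eta$. At a critical point, $\Delta f_0=\eta\Delta S/S>0$. Finally, extend $f_0$ to $M$ by a cutoff.
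\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-char}]
Solutions of $Lu=0$ obey the maximum and minimum principles, and these pass to uniform limits. So (ii) implies (i).

Assume (i), and put $Z=\overline\Omega$ and $\sigma=\ve/6$. Apply Lemma \ref{lem-max} to $f$ and to $-f$, and subtract $3\sigma$. This gives smooth functions $f_\pm$ with
\[
\pm f-5\sigma<f_\pm<\pm f-\sigma\quad\text{on }Z,
\]
each having positive Laplacian at its own critical points in $Z$. These properties are stable under $C^2$-small changes. So we may assume that $f_\pm$ are Morse functions, with finitely many critical points in $Z$.

Suppose that $x\in Z$ is critical for $f_-$ but not for $f_+$. Add to $f_+$ the function $A\,d(\cdot,x)^2\zeta(d(\cdot,x)/r)$, with the constant $A$ so large that $\Delta f_+(x)$ becomes positive. For small $r$, this change is $C^1$-small and supported away from the other critical points of $f_\pm$, so it creates no critical point. Do this at each such $x$, and likewise with the signs exchanged. Then \eqref{eq-crit} holds with $\beta=0$.

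Theorem \ref{thm-sub} with accuracy $\sigma$ gives $f-\ve<u_+<f<-u_-<f+\ve$ on $Z$. Lemma \ref{lem-sandwich}, applied on each component of $(\Omega,\tilde g)$, proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-harnack}]
Let $M$ be the ball of radius $3/2$ concentric with $B$. The function $f_k=(1+e^{-kx_1})^{-1}$ has no critical point in $M$, so it satisfies condition (i) of Theorem \ref{thm-char}. On $\overline B$, its values lie in a compact subset of $(0,1)$. Apply the theorem with $\Omega=B$ and sufficiently small $\ve_k\to0$, and extend the resulting metrics by the round metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-liouville}]
Let $\gamma>0$ be small. In this proof $c$ and $C$ may depend on $\gamma$, but the constant $C_*$ of \eqref{eq-quant} does not. Put $r=|x|$ and $\varrho=(1+r^2)^{1/2}$. Consider the smooth metric
\[
g=dr^2+\varphi(r)^2g_{S^{n-1}},\qquad\varphi(0)=0,\quad\varphi'=1-\gamma+\gamma\varrho^{-\gamma}.
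\]
It satisfies $(1-\gamma)^2g_{\R^n}\leq g\leq g_{\R^n}$ and $|D^jg|\leq C_j\varrho^{-j}$ for all $j$. The eigenvalues of its curvature operator are $-\varphi''/\varphi$ and $(1-\varphi'^2)/\varphi^2$. Both lie between $c\varrho^{-2-\gamma}$ and $C\varrho^{-2}$.

Let
\[
f(x)=\frac{x_1}r\,\omega(r),\qquad\omega(r)=\frac r\varrho\,(2-\varrho^{-\gamma}).
\]
This function is smooth, has range $(-2,2)$, and satisfies $|D^jf|\leq C_j\varrho^{-j}$. Since $\omega'\geq\gamma\varrho^{-1-\gamma}$ and $\omega/r\geq\varrho^{-1}$, we have $|\nabla f|\geq\gamma\varrho^{-1-\gamma}$.

We run Steps 1 and 2 of the proof of Theorem \ref{thm-sub} with $Z=\R^n$, $\beta=0$, $\ve=\frac12$ and $f_\pm=\pm f-\frac12$. We may take $K=C\varrho^{-2}$ in \eqref{eq-K}. For small $c$, the function $\ell=c\varrho^{1-\gamma}$ is a $(K,\kappa)$-scale satisfying \eqref{eq-ell}. In place of Step 3, choose $k_i$ by
\[
A\varrho(x_i)^{6\gamma}\leq2^{k_i}<2A\varrho(x_i)^{6\gamma},
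\]
where $A\geq2^{k_0}$ is a constant. On $\cE_i$, the function $\varrho$ is comparable to $\varrho(x_i)$. So \eqref{eq-quant} gives $|\tilde g-g|\leq C_*/A$ and, for large $A$,
\[
\fs_{\tilde g}(\Rm_{\tilde g})\geq\big(c-CA^{-1/2}\big)\varrho^{-2-\gamma},\qquad
|\Rm_{\tilde g}|\leq C_A\,\varrho^{-2+2\gamma+6\gamma\log_2C_*}.
\]
Choose $\gamma$ with $2\gamma+6\gamma\log_2C_*\leq\alpha/2$, and then take $A$ large. The metric $\tilde g$ then has all the stated properties.

Finally, $f-1<u_+<f<-u_-<f+1$. Lemma \ref{lem-sandwich} gives a $\Ld$-elliptic operator $L$ on $(\R^n,\tilde g)$ and a smooth solution of $Lu=0$ with $|u-f|<1$. Since $f$ has range $(-2,2)$, the solution $u$ is bounded and nonconstant.
\end{proof}

\end{document}
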